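\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Dom}{\mathrm{Dom}}
\newcommand{\Ran}{\mathrm{Ran}\,}
\newcommand{\Eex}{E^{\mathrm{ex}}}
\newcommand{\Bex}{B^{\mathrm{ex}}}
\newcommand{\tE}{\widetilde E}
\newcommand{\tK}{\widetilde K}
\newcommand{\hK}{\widehat K}
\renewcommand{\Re}{\mathrm{Re}}

\begin{document}

\title{Electron dynamics in time-dependent fields in non-relativistic QED without infrared cutoff}
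\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an electron, with or without spin, that is weakly coupled to the quantized radiation field and driven by time-dependent external electromagnetic fields varying on the scale $\varepsilon^{-1}$. The photons are massless and there is {\it no infrared cutoff}. We first prove that, at fixed total momentum, the mean velocity in states of excess energy at most $\lambda$ differs from the group velocity by $O(\lambda)$. We then use the excess energy as a Lyapunov functional, as in the theory of solitary waves, to show that the dressed electron obeys the Lorentz equation with the renormalized dispersion law, for times up to order $|\log\varepsilon|/\varepsilon$. We end with two applications, to cyclotron motion and to acceleration by an electric pulse.
\end{abstract}

\section{Introduction}

\subsection{Heuristic discussion and earlier results}

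In non-relativistic quantum electrodynamics, an electron travels together with a cloud of photons. Let $E(p)$ be the lowest energy of the coupled system at total momentum $p$. If external fields vary on a length scale $\varepsilon^{-1}\gg1$, the dressed electron is expected to move as a classical particle with kinetic energy $E(p)$. The relevant time scale is $\varepsilon^{-1}$, since this is how long the external force needs to change the momentum by an amount of order one. Deriving this law from the Schr\"odinger equation is what identifies the spectrally defined renormalized mass with the mass measured in a deflection experiment; see \cite[Chapters 15 and 16]{Sp}.

For a charge coupled to a classical field, the law was derived in \cite{KKS,KS}. In the quantum case it is known when the mass shell is isolated from the rest of the spectrum, as it is for massive bosons; see Teufel and Spohn \cite{TS}, and \cite{PST,Te,Sp}. For massless photons there is no gap. Moreover, $E(p)$ is not an eigenvalue when $\nabla E(p)\neq0$ \cite{HH}, so that even adiabatic theorems without a gap condition \cite{AE} do not apply. Tenuta and Teufel \cite{TT} and Tenuta \cite{Ten} treat massless fields in a different limit, in which the particle velocities tend to zero.

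The closest result is due to Bach, Chen, Faupin, Fr\"ohlich and Sigal \cite{BCFFS}. For a static electric potential, weak coupling and slowly varying initial data, they approximate the dynamics in norm by an effective Schr\"odinger evolution with kinetic energy $E(p)$. Their error bound is small only for times much shorter than $\varepsilon^{-1}$. To our knowledge, the law of motion on the time scale $\varepsilon^{-1}$ has remained open for massless photons. We prove it here, for weak coupling. We allow spin, magnetic fields and time dependence, and we reach times of order $|\log\varepsilon|/\varepsilon$.

The strategy is taken from Abou Salem's work \cite{AS} on solitary waves in time-dependent potentials, which builds on \cite{FGJS}. There, the Lyapunov functional is the energy in excess of that of the soliton with the current parameters. When it is differentiated using the energy balance and Ehrenfest's theorem, the time derivative of the potential cancels. What remains is bounded, up to a small source, by the slow rate times the functional itself. The functional therefore grows by at most a fixed factor per unit of slow time, which gives the logarithmic time scale.

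For the electron, the analogous quantity is $K=H(p)-E(p)\ge0$, where $H(p)$ is the Hamiltonian at total momentum $p$. It suits the infrared problem, because an accelerated charge emits infinitely many photons but very little energy. In an electric potential one finds formally, in slow time,
\begin{equation}\label{eq:heur}
\frac{d}{dt}\langle K\rangle\approx-\big\langle\nabla V\cdot(v-\nabla E(p))\big\rangle ,
\end{equation}
where $v$ is the velocity operator. Positivity of $K$ bounds the right side only by $C\langle K\rangle^{1/2}$, which does not propagate smallness. For solitons, the corresponding term is removed by the skew-orthogonal decomposition. Here there is no ground state around which to decompose, and we use two other facts. The first is the estimate
\begin{equation}\label{eq:keyintro}
\big\|\one(K\le\lambda)\,(v-\nabla E(p))\,\one(K\le\lambda)\big\|\le C\lambda ,
\end{equation}
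which is the main new ingredient. The second is that, for a smooth cutoff function of $K$, all terms in the time derivative that are not covered by \eqref{eq:keyintro} are commutators with $H(p)$. They can be absorbed into a small correction of the Lyapunov functional.

Several tools come from earlier work. We prove \eqref{eq:keyintro} by lowering an infrared cutoff step by step, following the scheme of Pizzo \cite{Pi}; see also \cite{CFP,FP}, and \cite{CFFS} for the use of an infrared decomposition just above the bottom of the spectrum. The concavity and pull-through arguments go back to Fr\"ohlich \cite{Fr}, and the Kramers symmetry is from \cite{LMS}. Correcting observables by commutators is standard in space-adiabatic theory \cite{PST,Te}. Uniform bounds on the second derivatives of $E$ are due to Chen \cite{Ch} and to Fr\"ohlich and Pizzo \cite{FP}. We obtain the version that we need within the same induction.

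\subsection{Notation}

We set $\hbar$, the speed of light and the bare electron mass equal to one. The Fock space over $L^2(\bbR^3\times\{1,2\})$ is $\cF$, and $\cH=\bbC^2\otimes\cF$. The annihilation and creation operators are $b(k)$ and $b^*(k)$. The polarization index is suppressed, and $\int dk$ includes the sum over it. The field energy and momentum are
\[
H_f=\int |k|\,b^*(k)b(k)\,dk,\qquad P_f=\int k\,b^*(k)b(k)\,dk .
\]
Note that $|P_f|\le H_f$. We put $\cN=1+P_f^2+H_f$. The finite-particle vectors whose wave functions have bounded support form a core $\cD$ for $\cN$.

Scalar products are antilinear in the first argument. The form of a semibounded operator $T$ is $T[\cdot,\cdot]$, and $T[\phi]=T[\phi,\phi]$. For a vector of operators, $\|v\phi\|^2=\sum_j\|v_j\phi\|^2$. We write $X\circ Y=\frac12(XY+YX)$, and we sum over repeated spatial indices.

\subsection{Description of the problem}

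Fix an ultraviolet cutoff $\Lambda<\infty$. Let $G(k)=\one(|k|\le\Lambda)|k|^{-1/2}\mathsf e(k)$, where the two polarization vectors $\mathsf e(k)$ are real, orthonormal and orthogonal to $k$. The quantized fields are
\[
A(y)=\int G(k)\big(e^{ik\cdot y}b(k)+e^{-ik\cdot y}b^*(k)\big)dk,\qquad B(y)=\nabla\times A(y).
\]
Let $S$ be one half times the vector of Pauli matrices. The choice $S=0$, which describes a spinless electron, is also allowed everywhere below.

We use macroscopic variables $(t,x)$, the microscopic ones being $(t/\varepsilon,x/\varepsilon)$. The external potentials are $V(t,x)$ and $a(t,x)$, with fields
\[
\Eex=-\nabla V-\partial_ta,\qquad \Bex=\nabla\times a .
\]
The Pauli--Fierz Hamiltonian on $L^2(\bbR^3;\cH)$, with coupling constant $g$, is
\[
\tfrac12\big(-i\varepsilon\nabla_x-a+gA(x/\varepsilon)\big)^2+S\cdot\big(gB(x/\varepsilon)-\varepsilon\Bex\big)+H_f+V .
\]
We conjugate it by $e^{ix\cdot P_f/\varepsilon}$. This does not change the distribution of the position $x$, and it turns $\hat p=-i\varepsilon\nabla_x$ into the total momentum. With $A=A(0)$ and $B=B(0)$, the evolution equation becomes
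\begin{equation}\label{eq:PF}
\begin{gathered}
i\varepsilon\partial_t\Psi_t=H^\varepsilon(t)\Psi_t,\\
H^\varepsilon(t)=\tfrac12(\hat p-a-P_f+gA)^2+S\cdot(gB-\varepsilon\Bex)+H_f+V .
\end{gathered}
\end{equation}
The velocity and the Hamiltonian at total momentum $p\in\bbR^3$, without external fields, are the operators
\[
v(p)=p-P_f+gA,\qquad H(p)=\tfrac12v(p)^2+gS\cdot B+H_f
\]
on $\cH$. We define the dispersion law and the excess energy by
\[
E(p)=\inf\mathrm{spec}\,H(p),\qquad K(p)=H(p)-E(p).
\]
The expected equations for the position $q$ and the kinetic momentum $\xi=p-a(t,q)$ are
\begin{equation}\label{eq:Lorentz}
\dot q=\nabla E(\xi),\qquad \dot\xi=\Eex(t,q)+\nabla E(\xi)\times\Bex(t,q).
\end{equation}
In the range of parameters considered, $\nabla E$ is Lipschitz continuous (Proposition \ref{pr:static}), so \eqref{eq:Lorentz} has unique solutions.

Here is our result for wave packets. Theorem \ref{th:main} below covers arbitrary initial states.

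\begin{theorem}\label{th:intro}
For each $p_*\in(0,1)$ there is $g_0>0$ with the following property. Let $0\le g\le g_0$, and let $V,a$ be smooth and bounded, together with all their derivatives. Let $(q(t),\xi(t))$ solve \eqref{eq:Lorentz} with initial value $(q_0,\xi_0)$, and assume $|\xi(t)|\le p_*$ for $0\le t<T\le\infty$. Suppose that, for some fixed $M$, the normalized initial state satisfies
\begin{gather*}
\|(x-q_0)\Psi_0\|+\|(\hat p-a(0,x)-\xi_0)\Psi_0\|\le M\varepsilon^{1/2},\\
\big(H^\varepsilon(0)-V(0,x)\big)[\Psi_0]\le E(\xi_0)+M\varepsilon^{1/2}.
\end{gather*}
Then there is $c>0$, independent of $\varepsilon$ and $T$, such that for all sufficiently small $\varepsilon$ the solution of \eqref{eq:PF} satisfies
\[
\int_{|x-q(t)|>\varepsilon^c}\|\Psi_t(x)\|^2_{\cH}\,dx\le\varepsilon^c,\qquad 0\le t<\min(T,c|\log\varepsilon|).
\]
\end{theorem}

The hypotheses say that the electron is localized in phase space and has nearly the least energy compatible with its momentum. Nothing else is assumed about its photon cloud.

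Section \ref{sec:main} contains the general statement, and Section \ref{sec:wp} recalls why the dynamics exists. Estimate \eqref{eq:keyintro} is proved in Section \ref{sec:static}, and the theorems in Section \ref{sec:proof}. The applications are in Section \ref{sec:appl}. The Appendix supplies a semiclassical version of Ehrenfest's theorem.

\section{Main Result}\label{sec:main}

\subsection{The Model}

We fix $p_*\in(0,1)$ and make two assumptions.
\begin{itemize}
\item[(A1)] {\it Coupling.} $0\le g\le g_0$, where $g_0>0$ is sufficiently small, depending only on $\Lambda$ and $p_*$.
\item[(A2)] {\it External potentials.} The functions $V:\bbR\times\bbR^3\to\bbR$ and $a:\bbR\times\bbR^3\to\bbR^3$ are smooth and bounded, together with all their derivatives.
\end{itemize}

We describe a state by the joint distribution of position, kinetic momentum and excess energy. Let
\begin{gather*}
\varphi_{q,p}(x)=(\pi\varepsilon)^{-3/4}e^{ip\cdot x/\varepsilon-|x-q|^2/(2\varepsilon)},\\
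(W\Psi)(q,p)=(2\pi\varepsilon)^{-3/2}\int\overline{\varphi_{q,p}(x)}\,\Psi(x)\,dx .
\end{gather*}
The coherent state transform $W$ is an isometry from $L^2(\bbR^3;\cH)$ into $L^2(\bbR^6;\cH)$. To a normalized solution of \eqref{eq:PF} we associate the probability measure $\mu_t(dq\,d\xi\,d\kappa)$ on $\bbR^6\times[0,\infty)$ given by
\begin{equation}\label{eq:mu}
\int f\,d\mu_t=\int\big\langle W\Psi_t(q,p),\,f(q,\xi,K(\xi))\,W\Psi_t(q,p)\big\rangle\,dq\,dp,\qquad \xi=p-a(t,q),
\end{equation}
for bounded Borel functions $f$.

\begin{remark}\label{rm:marg}
The distributions of $q$ and $p$ under $\mu_t$ are the quantum mechanical distributions of $x$ and $\hat p$, convolved with a Gaussian of variance $\varepsilon/2$ in each coordinate.
\end{remark}

\begin{remark}
States as in Theorem \ref{th:intro} exist for a suitable $M$. Take $\varphi_{q_0,p_0}\otimes\phi$, where $p_0=\xi_0+a(0,q_0)$ and $\phi$ is any unit vector with $K(\xi_0)[\phi]\le\varepsilon^{1/2}$. Such vectors exist by the definition of $E$.
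\end{remark}

\subsection{Statement of the Main Result}

Let $\Phi_t$ be the solution map of \eqref{eq:Lorentz} from time $0$ to time $t$.

\begin{theorem}\label{th:main}
Assume (A1) and (A2). There are constants $C,c>0$, depending only on $\Lambda,p_*,V,a$, for which the following holds. Let $0<\varepsilon\le1$, $\varepsilon^c\le\lambda\le1$ and $t\ge0$, and put
\[
\eta=Ce^{Ct}\lambda^{1/2}.
\]
Let $\Sigma\subset\bbR^6$ be a Borel set of initial values whose trajectories under \eqref{eq:Lorentz} satisfy $|\xi(s)|\le p_*$ for $0\le s\le t$. Then every normalized solution of \eqref{eq:PF} satisfies
\begin{equation}\label{eq:main}
\mu_t\Big(\mathrm{dist}\big((q,\xi),\Phi_t(\Sigma)\big)\le\eta,\ \ \kappa\le\eta^2\Big)\ \ge\ \mu_0\big(\Sigma\times[0,\lambda]\big)-\eta .
\end{equation}
\end{theorem}

Thus any part of a state that starts near the mass shell stays near it and is transported by the classical flow. Letting $\varepsilon\to0$ gives a theorem of Egorov type.

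\begin{corollary}\label{co:egorov}
Assume (A1) and (A2), and fix $t\ge0$. Let $\nu$ be a probability measure on $\bbR^6$ such that $\nu$-almost every trajectory satisfies $|\xi(s)|<p_*$ on $[0,t]$. If $\mu_0\to\nu\otimes\delta_0$ weakly as $\varepsilon\to0$, then $\mu_t\to((\Phi_t)_*\nu)\otimes\delta_0$ weakly.
\end{corollary}

\begin{remark}
The coupling constant stays fixed as $\varepsilon\to0$, and $E$ is the exact dispersion law. The restriction $p_*<1$ excludes the regime of Cherenkov radiation. We do not approximate $\Psi_t$ in norm, and we do not describe the precession of the spin. The exponent $c$ is not optimized.
\end{remark}

\section{Well-posedness of the nonautonomous Pauli--Fierz dynamics}\label{sec:wp}

The facts in this section are standard; see \cite{Sp}. For $0\le\sigma\le1$, let $\cF_\sigma$ be the Fock space of photons with $|k|\ge\sigma$, and let $\cH_\sigma=\bbC^2\otimes\cF_\sigma$. Restricting all integrals to $|k|\ge\sigma$ defines $A_\sigma$, $B_\sigma$, $v_\sigma(p)$ and $H_\sigma(p)$ on $\cH_\sigma$, and hence $E_\sigma(p)$ and $K_\sigma(p)$. The value $\sigma=0$ gives the original model. We keep the symbols $H_f,P_f,\cN,\cD$ on $\cH_\sigma$.

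The usual bounds on creation and annihilation operators give, uniformly in $\sigma$,
\begin{equation}\label{eq:fields}
\|A_\sigma\phi\|+\|B_\sigma\phi\|\le C\|(H_f+1)^{1/2}\phi\|,\qquad\|A_\sigma^2\phi\|\le C\|(H_f+1)\phi\|.
\end{equation}

\begin{proposition}\label{pr:wp}
Let $g$ be small, depending only on $\Lambda$.
\begin{itemize}
\item[(i)] $H_\sigma(p)$ is self-adjoint on $\Dom(\cN)$ and is an analytic family of type (A) in $(p,g)$. Its graph norm is equivalent to that of $\cN$, uniformly for bounded $p$. Moreover,
\begin{equation}\label{eq:v2}
v_\sigma(p)^2\le2(H_\sigma(p)+1).
\end{equation}
\item[(ii)] Under (A2), $H^\varepsilon(t)$ is self-adjoint on $\Dom((\hat p-P_f)^2+H_f)$. Equation \eqref{eq:PF} has a unitary propagator that preserves this domain, and solutions with data in the domain are differentiable in $t$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $H^0(p)=\frac12(p-P_f)^2+H_f$. Since $k\cdot G(k)=0$,
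\[
H_\sigma(p)-H^0(p)=gA_\sigma\cdot(p-P_f)+\tfrac12g^2A_\sigma^2+gS\cdot B_\sigma .
\]
By \eqref{eq:fields}, this operator is bounded relative to $H^0(p)+1$ with bound $Cg$, uniformly in $p$. The Kato--Rellich theorem gives (i), with \eqref{eq:v2} following from $gS\cdot B_\sigma+H_f\ge-1$.

In (ii), the terms containing $a$ or $V$ are infinitesimally bounded. They are also norm differentiable in $t$ as maps from the domain to $L^2(\bbR^3;\cH)$. The propagator then exists by \cite[Theorem X.70]{RS}.
\end{proof}

Since $|P_f|\le H_f$, the space $\Dom(H_f)$ lies between the operator domain and the form domain of $H_\sigma(p)$, with continuous embeddings.

\section{Properties of the fiber Hamiltonians}\label{sec:static}

This section is devoted to the following statement.

\begin{proposition}\label{pr:static}
For each $r\in(0,1)$ there are $g_0,C>0$ such that the following holds for $0\le g\le g_0$.
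\begin{itemize}
\item[(i)] $E$ is of class $C^{1,1}$ on $\{|p|\le r\}$, and $\frac12\le\nabla^2E\le1$ almost everywhere on this ball.
\item[(ii)] For $|p|\le r$, $\lambda>0$ and $j=1,2,3$,
\[
\big\|\one(K(p)\le\lambda)\,(v_j(p)-\partial_jE(p))\,\one(K(p)\le\lambda)\big\|\le C\lambda .
\]
\end{itemize}
\end{proposition}

Put $r_1=(1+r)/2$ and $\gamma=(1-r_1)/64$. In this section, constants $C$ depend only on $r$ and $\Lambda$. In particular, they are independent of $g$ and of the infrared cutoffs. The coupling $g$ is always assumed small, depending on $r$ and $\Lambda$.

\subsection{The ground state energy}

\begin{lemma}\label{lm:Landau}
For $0\le\sigma\le1$, $|p|\le r_1$ and $k\in\bbR^3$, we have $|E_\sigma(p)|\le1$ and
\begin{equation}\label{eq:Landau}
E_\sigma(p-k)\ge E_\sigma(p)-(1-16\gamma)|k| .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:fields}, $H_\sigma(p)\ge(1-Cg)H^0(p)-Cg$ for all $p$. Also $H^0(p)\ge\frac12\min(|p|,1)^2$, because $H_f\ge|P_f|$. Using the vacuum as a trial state for the upper bound, we obtain
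\begin{equation}\label{eq:Ebounds}
\tfrac12\min(|p|,1)^2-Cg\le E_\sigma(p)\le\tfrac12|p|^2+Cg,\qquad p\in\bbR^3.
\end{equation}
The function $E_\sigma(p)-\frac12|p|^2$ is an infimum of affine functions, hence concave, and it is $O(g)$ on the unit ball. Its Lipschitz constant on the ball of radius $r_2=(1+r_1)/2=1-32\gamma$ is therefore $O(g)$. This proves \eqref{eq:Landau} when $|p-k|\le r_2$. When $|p-k|>r_2$, \eqref{eq:Ebounds} gives $E_\sigma(p-k)\ge E_\sigma(p)$.
\end{proof}

Let $\vartheta$ be complex conjugation on $\cH_\sigma$, followed by the second Pauli matrix. This antiunitary map commutes with $A_\sigma$, $P_f$ and $H_f$, and it anticommutes with $S$ and $B_\sigma$. Hence it commutes with $H_\sigma(p)$. Since $\vartheta^2=-1$, every eigenvalue of finite multiplicity has even multiplicity. This is the Kramers degeneracy of \cite{LMS}.

\begin{lemma}\label{lm:pert}
Suppose that $0$ is an isolated eigenvalue of $K_\sigma(p)$ of multiplicity two, with eigenprojection $Q$. Then $E_\sigma$ is analytic near $p$. For a unit vector $\omega\in\bbR^3$, put
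\[
D=\omega\cdot(v_\sigma-\nabla E_\sigma),\qquad m_\sigma=1-\partial_\omega^2E_\sigma .
\]
Then $QDQ=0$ at $p$. For each unit vector $\psi\in\Ran Q$, the vector $\psi_1=-K_\sigma^{-1}D\psi\in\Ran(1-Q)$ satisfies
\begin{equation}\label{eq:pert}
m_\sigma=2\langle\psi_1,K_\sigma\psi_1\rangle,\qquad\partial_\omega m_\sigma=-6\langle\psi_1,D\psi_1\rangle .
\end{equation}
\end{lemma}

\begin{proof}
By the Kramers degeneracy, the eigenvalue does not split near $p$. So it is analytic, as is its projection \cite[Chapter VII]{Ka}. Along the line $p+s\omega$, parallel transport gives normalized eigenvectors $\psi(s)$, analytic in graph norm, with $\psi(0)=\psi$ and $Q\dot\psi=0$.

We have $\dot K_\sigma=D$ and $\dot D=m_\sigma$. Differentiating $K_\sigma\psi=0$ gives
\[
K_\sigma\dot\psi+D\psi=0,\qquad K_\sigma\ddot\psi+2D\dot\psi+m_\sigma\psi=0 .
\]
The first equation shows that $QD\psi=0$ and $\dot\psi=\psi_1$. The scalar product of the second with $\psi$ gives $m_\sigma=2\langle\dot\psi,K_\sigma\dot\psi\rangle$. Consequently
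\[
\dot m_\sigma=2\langle\dot\psi,D\dot\psi\rangle+4\Re\langle\dot\psi,K_\sigma\ddot\psi\rangle=-6\langle\dot\psi,D\dot\psi\rangle .\qedhere
\]
\end{proof}

We call a pair $(\sigma,p)$ with $\sigma>0$ {\it regular} if both of the following hold:
\begin{itemize}
\item[(R1)] the spectrum of $K_\sigma(p)$ in $[0,\gamma\sigma)$ consists of the eigenvalue $0$, with multiplicity two;
\item[(R2)] $m_\sigma(p)\le\frac12$ for every direction $\omega$.
\end{itemize}

\subsection{Decomposition into hard and soft photons}

Let $0\le\tau<\sigma\le1$. The space $\cH_\tau$ is the tensor product of $\cH_\sigma$ with the Fock space of the {\it soft} photons, $\tau\le|k|<\sigma$. We denote the soft parts of $A,B,P_f,H_f$ by $A^s,B^s,P^s,h$. Then
\[
v_\tau(p)=v_\sigma(p)+w,\qquad w=gA^s-P^s,\qquad|P^s|\le h .
\]
Write $A^s_-,B^s_-$ for the annihilation parts. Since $\int_{|k|<\sigma}|k|^l|G(k)|^2dk\le C\sigma^{l+2}$ for $l\ge-1$, we have
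\begin{equation}\label{eq:soft}
\begin{split}
\|A^s_-\phi\|+\sigma^{-1}\|B^s_-\phi\|&\le C\sigma^{1/2}\|h^{1/2}\phi\|,\\
\|A^s\phi\|+\sigma^{-1}\|B^s\phi\|&\le C\sigma^{1/2}\|(h+\sigma)^{1/2}\phi\| .
\end{split}
\end{equation}
We put $\hK_\sigma(p)=\min(K_\sigma(p),1)$. The next lemma plays the role that coercivity of the Lyapunov functional has for solitons.

\begin{lemma}\label{lm:coer}
For $|p|\le r_1$,
\begin{gather}
|E_\tau(p)-E_\sigma(p)|\le C\sigma,\label{eq:Ediff}\\
K_\tau(p)\ge2\gamma\big(\hK_\sigma(p)+h\big)-\gamma^2\sigma .\label{eq:coer}
\end{gather}
\end{lemma}

\begin{proof}
We first show that, for every $k\in\bbR^3$,
\begin{equation}\label{eq:shift}
H_\sigma(p-k)-E_\sigma(p)\ge4\gamma\hK_\sigma(p)-(1-12\gamma)|k| .
\end{equation}
For $|k|\ge1$ this follows from \eqref{eq:Landau} and $\hK_\sigma\le1$. For $|k|\le1$, put $\theta=4\gamma$. Since $H_\sigma$ is quadratic in $p$ with Hessian $1$,
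\[
H_\sigma(p-k)=\theta H_\sigma(p)+(1-\theta)H_\sigma\Big(p-\frac k{1-\theta}\Big)-\frac{\theta|k|^2}{2(1-\theta)} .
\]
Applying \eqref{eq:Landau} to the second term gives \eqref{eq:shift}.

Now let $\phi\in\cD$ and $z=v_\sigma(p)-P^s$. Transversality gives $[z_j,A^s_{-,j}]=0$ after summation over $j$. Hence
\begin{align*}
\tfrac12\|v_\tau(p)\phi\|^2&\ge\tfrac12\|z\phi\|^2+2g\Re\langle z_j\phi,A^s_{-,j}\phi\rangle\\
&\ge(\tfrac12-Cg\sigma)\|z\phi\|^2-g\,h[\phi].
\end{align*}
Also $gS\cdot B^s\ge-gh-Cg\sigma$. We work in the joint spectral representation of $P^s$ and $h$, where $z=v_\sigma(p-P^s)$. By \eqref{eq:v2},
\[
H_\tau(p)\ge(1-Cg\sigma)H_\sigma(p-P^s)+(1-2g)h-Cg\sigma .
\]
We insert \eqref{eq:shift} with $k=P^s$ and use $|P^s|\le h$. For small $g$ this yields
\[
H_\tau(p)-E_\sigma(p)\ge2\gamma(\hK_\sigma(p)+h)-Cg\sigma .
\]
Trial states without soft photons show that $E_\tau(p)\le E_\sigma(p)+Cg^2\sigma^2$. Both claims follow once $Cg\le\gamma^2$.
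\end{proof}

\begin{lemma}\label{lm:moment}
Let $|p|\le r_1-\sigma$, and let $\phi$ be a unit vector in the range of $\one(K_\tau(p)\le\sigma)$. Then
\[
\|h\phi\|+\|w\phi\|\le C\sigma,\qquad\|B^s\phi\|\le C\sigma^2 .
\]
\end{lemma}

\begin{proof}
On $\cD$, and for almost every soft $k$, the commutation relations give
\[
b(k)H_\tau(p)=\big(H_\tau(p-k)+|k|\big)b(k)+gG(k)\cdot v_\tau(p)-igS\cdot(k\times G(k)).
\]
By \eqref{eq:Landau}, and by \eqref{eq:coer} at the point $p-k$,
\[
H_\tau(p-k)+|k|-E_\tau(p)\ge K_\tau(p-k)\ge2\gamma h-\sigma .
\]
For $\phi\in\cD$, with integrals over soft momenta, we have
\begin{gather*}
\langle h\phi,K_\tau(p)\phi\rangle=\int|k|\,\langle b(k)\phi,b(k)K_\tau(p)\phi\rangle\,dk,\\
\int|k|\,h[b(k)\phi]\,dk=\|h\phi\|^2-\int|k|^2\|b(k)\phi\|^2dk\ge\|h\phi\|^2-\sigma h[\phi].
\end{gather*}
Together with the Cauchy--Schwarz inequality, these relations imply
\[
\Re\langle h\phi,K_\tau(p)\phi\rangle\ge2\gamma\|h\phi\|^2-C\sigma h[\phi]-C\sigma^{3/2}h[\phi]^{1/2}\big(\|v_\tau(p)\phi\|+\|\phi\|\big).
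\]
This inequality extends to $\Dom(\cN)$ by continuity.

For $\phi$ as in the statement, \eqref{eq:coer} gives $h[\phi]\le C\sigma$, and \eqref{eq:v2} gives $\|v_\tau(p)\phi\|\le C$. Thus $2\gamma\|h\phi\|^2\le\sigma\|h\phi\|+C\sigma^2$, and so $\|h\phi\|\le C\sigma$. The other two bounds follow from \eqref{eq:soft} and $|P^s|\le h$.
\end{proof}

\begin{lemma}\label{lm:vel}
Let $(\sigma,p)$ be regular, with $|p|\le r_1-\sigma$, and let $0\le\tau<\sigma$. Put $\Pi=\one(K_\tau(p)\le\gamma^2\sigma/2)$. Then
\[
\big\|\Pi\,(v_{\tau,j}(p)-\partial_jE_\sigma(p))\,\Pi\big\|\le C\sigma,\qquad j=1,2,3.
\]
\end{lemma}

\begin{proof}
We omit the argument $p$. Let $Q$ be the ground state projection of $H_\sigma$, tensored with the identity on the soft photons. It commutes with $w,h,B^s$ and is bounded on $\Dom(H_f)$. Put $D_j=v_{\sigma,j}-\partial_jE_\sigma$.

By Lemma \ref{lm:pert} and (R2), $QD_jQ=0$ and $\|K_\sigma^{-1/2}D_jQ\|\le\frac12$. By \eqref{eq:v2}, $\|D_jQ\|\le C$. Since $\hK_\sigma^{-1}\le K_\sigma^{-1}+1$ on $\Ran(1-Q)$,
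\begin{equation}\label{eq:DQ}
\|\hK_\sigma^{-1/2}D_jQ\|\le C .
\end{equation}

\noindent{\it Step 1. The hard photons are close to their ground state.}
For $\phi\in\Ran\Pi$, write $\phi^\perp=(1-Q)\phi$. On $\Ran(1-Q)$ we have $\hK_\sigma\ge\gamma\sigma$, by (R1). So \eqref{eq:coer} gives
\begin{equation}\label{eq:perp}
K_\tau[\phi^\perp]\ge\gamma\|\hK_\sigma^{1/2}\phi^\perp\|^2\ge\gamma^2\sigma\|\phi^\perp\|^2 .
\end{equation}
Let $n$ be the supremum of $K_\tau[\phi^\perp]^{1/2}$ over unit vectors $\phi\in\Ran\Pi$. It is finite, since these vectors form a bounded subset of $\Dom(H_f)$.

Fix such a vector. As forms on $\Dom(H_f)$,
\[
H_\tau=H_\sigma+v_\sigma\cdot w+\tfrac12w^2+gS\cdot B^s+h .
\]
Only the second and fourth terms connect $Q\phi$ with $\phi^\perp$. Hence
\[
K_\tau[\phi^\perp,Q\phi]=\langle\phi^\perp,D_jQ\,w_j\phi\rangle+g\langle\phi^\perp,S_jQ\,B^s_j\phi\rangle .
\]
By \eqref{eq:DQ}, \eqref{eq:perp} and Lemma \ref{lm:moment}, the modulus of the right side is at most $C\sigma n$.

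The vector $K_\tau\phi$ also lies in $\Ran\Pi$, and its norm is at most $\gamma^2\sigma/2$. Applying \eqref{eq:perp} to $\phi$ and to $K_\tau\phi$ gives
\[
|\langle\phi^\perp,K_\tau\phi\rangle|=|\langle\phi^\perp,(K_\tau\phi)^\perp\rangle|\le\tfrac12n^2 .
\]
Since $K_\tau[\phi^\perp]=\langle\phi^\perp,K_\tau\phi\rangle-K_\tau[\phi^\perp,Q\phi]$, we find $n^2\le\frac12n^2+C\sigma n$. Thus $n\le C\sigma$, and
\begin{equation}\label{eq:perp2}
K_\tau[\phi^\perp]+\|\hK_\sigma^{1/2}\phi^\perp\|^2\le C\sigma^2,\qquad\|\phi^\perp\|^2\le C\sigma .
\end{equation}

\noindent{\it Step 2. The velocity.}
Let $Z=v_{\tau,j}-\partial_jE_\sigma=D_j+w_j$. By Lemma \ref{lm:moment}, \eqref{eq:DQ}, \eqref{eq:perp2} and \eqref{eq:v2},
\begin{align*}
|\langle Q\phi,ZQ\phi\rangle|&=|\langle Q\phi,w_j\phi\rangle|\le C\sigma,\\
|\langle\phi^\perp,ZQ\phi\rangle|&=|\langle\phi^\perp,D_jQ\phi\rangle|\le C\|\hK_\sigma^{1/2}\phi^\perp\|\le C\sigma,\\
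|\langle\phi^\perp,Z\phi^\perp\rangle|&\le C\|\phi^\perp\|\big(K_\tau[\phi^\perp]+\|\phi^\perp\|^2\big)^{1/2}\le C\sigma .
\end{align*}
So $|\langle\phi,Z\phi\rangle|\le C\sigma$ for all unit vectors in $\Ran\Pi$. As $\Pi Z\Pi$ is bounded and self-adjoint, this proves the lemma.
\end{proof}

\subsection{Removal of the infrared cutoff}

\begin{lemma}\label{lm:step}
Let $R\le r_1-\sigma$ and $\bar m\le\frac12$. Suppose that, for all $|p|\le R$, the pair $(\sigma,p)$ is regular and $m_\sigma(p)\le\bar m$ in every direction. Put $\tau=\gamma\sigma$. Then, for $|p|\le R$, the pair $(\tau,p)$ satisfies (R1), and
\begin{equation}\label{eq:grad}
|\nabla E_\tau(p)-\nabla E_\sigma(p)|\le C\sigma .
\end{equation}
For $|p|\le R-2\sigma^{1/2}$, we have $m_\tau(p)\le\bar m+C_*\sigma^{1/4}$ in every direction, where $C_*$ depends only on $r$ and $\Lambda$.
\end{lemma}

\begin{proof}
\noindent{\it Step 1. Gap and gradient.}
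The operator $\hK_\sigma+h$ has a two-dimensional kernel and is at least $\gamma\sigma$ on its orthogonal complement. By \eqref{eq:coer} and the min-max principle, the spectral subspace of $K_\tau(p)$ for $[0,\gamma^2\sigma)=[0,\gamma\tau)$ has dimension at most two. Since $0$ belongs to the spectrum, the Kramers degeneracy gives (R1).

By Lemma \ref{lm:pert}, $\nabla E_\tau$ is the expectation of $v_\tau$ in a ground state. Lemma \ref{lm:vel} now gives \eqref{eq:grad}.

\noindent{\it Step 2. Third derivatives.}
Let $|p|\le R-\sigma^{1/2}$ and $k=\pm\sigma^{1/2}\omega$. By (R2), $E_\sigma$ is convex on the ball of radius $R$. Together with \eqref{eq:Ediff} and \eqref{eq:grad}, this shows that
\[
H_\tau(p)+k\cdot v_\tau(p)+\tfrac12|k|^2=H_\tau(p+k)\ge E_\tau(p+k)\ge E_\tau(p)+k\cdot\nabla E_\tau(p)-C\sigma .
\]
Hence
\[
\pm\,\omega\cdot(v_\tau(p)-\nabla E_\tau(p))\le C\sigma^{-1/2}(K_\tau(p)+\sigma).
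\]
On the orthogonal complement of the ground states, $\sigma\le\gamma^{-2}K_\tau(p)$. Thus \eqref{eq:pert} implies
\begin{equation}\label{eq:Harnack}
|\partial_\omega m_\tau(p)|\le C\sigma^{-1/2}m_\tau(p).
\end{equation}

\noindent{\it Step 3. Second derivatives.}
Let $|p|\le R-2\sigma^{1/2}$ and $\ell=\sigma^{3/4}$. By \eqref{eq:grad}, the averages of $m_\tau$ and $m_\sigma$ over the segment from $p$ to $p+\ell\omega$ differ by at most $C\sigma/\ell=C\sigma^{1/4}$. By \eqref{eq:Harnack}, $m_\tau(p)$ is at most $\exp(C\sigma^{-1/2}\ell)$ times the average of $m_\tau$. Therefore
\[
m_\tau(p)\le e^{C\sigma^{1/4}}(\bar m+C\sigma^{1/4})\le\bar m+C_*\sigma^{1/4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:static}]
Put $\sigma_n=\gamma^n\sigma_0$, and fix $\sigma_0\in(0,1)$ so small that
\[
\sigma_0+2\sum_{n\ge0}\sigma_n^{1/2}<r_1-r,\qquad C_*\sum_{n\ge0}\sigma_n^{1/4}\le\tfrac14 .
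\]
For $g=0$ and $|p|\le r_1$, the operator $H_{\sigma_0}(p)$ has the double eigenvalue $\frac12|p|^2$, separated from the rest of the spectrum by at least $(1-r_1)\sigma_0=64\gamma\sigma_0$. By Proposition \ref{pr:wp} and the Kramers degeneracy, this eigenvalue remains double and is jointly analytic in $(p,g)$ for small $g$. After decreasing $g_0$ once more, $(\sigma_0,p)$ is therefore regular, with $m_{\sigma_0}(p)\le\frac14$, for all $|p|\le r_1$.

We now apply Lemma \ref{lm:step} repeatedly, starting with $R=r_1-\sigma_0$ and $\bar m=\frac14$. By the choice of $\sigma_0$, all pairs $(\sigma_n,p)$ are regular on a fixed ball of radius greater than $r$. On this ball $\frac12\le\nabla^2E_{\sigma_n}\le1$. By \eqref{eq:Ediff}, $E_{\sigma_n}\to E$ uniformly. By \eqref{eq:grad}, the gradients converge as well, and
\begin{equation}\label{eq:gradlim}
|\nabla E-\nabla E_{\sigma_n}|\le C\sigma_n .
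\end{equation}
This proves (i).

If $\lambda\le\gamma^2\sigma_0/2$, choose $n$ with $\gamma^2\sigma_{n+1}/2<\lambda\le\gamma^2\sigma_n/2$. Then (ii) follows from Lemma \ref{lm:vel}, with $\sigma=\sigma_n$ and $\tau=0$, and from \eqref{eq:gradlim}. For larger $\lambda$, \eqref{eq:v2} bounds the norm in (ii) by $C(1+\lambda)^{1/2}\le C'\lambda$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We construct a bounded Lyapunov functional that measures the probability of being close both to the classical trajectories and to the mass shell. The tolerance for the excess energy grows exponentially in slow time. This is a continuous form of the iteration over time intervals in \cite{AS}.

Put $r=(1+p_*)/2$ and $r'=(p_*+r)/2$, and let $g_0$ in (A1) be given by Proposition \ref{pr:static}. Denote the final time in Theorem \ref{th:main} by $t_1$. Since \eqref{eq:main} is trivial for $\eta\ge1$, we may assume that
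\begin{equation}\label{eq:small}
C_0e^{C_0t_1}\lambda^{1/2}\le1,
\end{equation}
where $C_0$ is any fixed large constant. From now on, constants may depend on $\Lambda,p_*,V,a$. They do not depend on $\varepsilon,\lambda,t_1,\Sigma$ or $\Psi_0$.

\subsection{Equations of motion for observables}

Consider functions $X(t,q,\xi)$ on $[0,t_1]\times\bbR^3\times\{|\xi|\le r'\}$, with values in the bounded operators on $\cH$. We call $X$ {\it tame} if it is smooth in norm and each derivative satisfies $\|\partial^\beta X\|\le C_\beta\lambda^{-N_\beta}$. We call $X$ {\it admissible} if $\cN X$ and $\cN X^*$ are tame and $X$ vanishes for $|\xi|$ near $r'$. In that case we extend it by zero. Products such as $Xv_j(\xi)$ are understood as their bounded extensions.

For a bounded function $X$, define
\[
\bbE_t[X]=\int\big\langle W\Psi_t(q,p),X(t,q,p-a(t,q))\,W\Psi_t(q,p)\big\rangle\,dq\,dp .
\]
This functional is positive, and $|\bbE_t[X]|\le\sup\|X\|$.

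Let $\Omega_{jk}=\partial_ja_k-\partial_ka_j$, so that $\Omega_{jk}u_k=(u\times\Bex)_j$ for $u\in\bbR^3$. The operator-valued analogue of the derivative along \eqref{eq:Lorentz} is
\begin{equation}\label{eq:L}
\cL X=\partial_tX+\Eex_j\partial_{\xi_j}X+v_k(\xi)\circ\big(\partial_{q_k}X+\Omega_{jk}\partial_{\xi_j}X\big)-i[S\cdot\Bex,X].
\end{equation}

\begin{lemma}\label{lm:Ehr}
Let $F$ and $Y$ be admissible, with $[H(\xi),F]=0$. Then, for some $C$ and $N$,
\[
\Big|\bbE_{t_1}[F]-\bbE_0[F]-\int_0^{t_1}\bbE_t\big[\cL F+i[H(\xi),Y]\big]\,dt\Big|\le C(1+t_1)\,\varepsilon\lambda^{-N}.
\]
\end{lemma}

The proof is in the Appendix.

\subsection{Control of the excess energy}

\subsubsection{The Lyapunov functional}

Let $\tE$ be the convolution of $E$ with a nonnegative radial mollifier of radius $\lambda$. By Proposition \ref{pr:static}(i), for $|\xi|\le r'$,
\begin{equation}\label{eq:moll}
0\le\tE-E\le\lambda^2,\qquad|\nabla\tE-\nabla E|\le\lambda,\qquad|\partial^\beta\tE|\le C_\beta\lambda^{2-|\beta|}\quad(|\beta|\ge2).
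\end{equation}
For the rest of this section, we write
\[
\tK=H(\xi)-\tE(\xi),\qquad D_j=\partial_{\xi_j}\tK=v_j(\xi)-\partial_j\tE(\xi).
\]
Then $\tK\ge-\lambda$. By Proposition \ref{pr:static}(ii) and \eqref{eq:moll},
\begin{equation}\label{eq:key}
\|\one(\tK\le3\lambda')\,D_j\,\one(\tK\le3\lambda')\|\le C_1\lambda'\qquad\text{for all }\lambda'\ge\lambda .
\end{equation}
Let $\mathsf F=\Eex+\nabla\tE\times\Bex$ be the smoothed Lorentz force. Fix a constant $L\ge1$, independent of $\lambda$, with $L\ge C_1\sup\sum_j|\mathsf F_j|$. Put
\[
\lambda_t=\lambda e^{Lt}.
\]
By \eqref{eq:small}, we may assume $\lambda_t\le1$ on $[0,t_1]$.

We first localize in phase space. Mollifying the indicator function of a neighbourhood of $\Sigma$ gives a smooth $\rho_0:\bbR^6\to[0,1]$ which equals $1$ on $\Sigma$, vanishes at distance greater than $\lambda^{1/2}$ from $\Sigma$, and satisfies $|\partial^\beta\rho_0|\le C_\beta\lambda^{-|\beta|/2}$. Multiply the vector field $(\nabla\tE,\mathsf F)$ by a fixed smooth cutoff in $\xi$, equal to $1$ for $|\xi|\le(p_*+r')/2$ and supported in $|\xi|<r'$. Let $\rho_t$ be the transport of $\rho_0$ by the flow of the resulting field.

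This field has a bounded Lipschitz constant. Where the cutoff equals $1$, it differs by $O(\lambda)$ from the field in \eqref{eq:Lorentz}. Gronwall's inequality and \eqref{eq:small} therefore give
\begin{equation}\label{eq:rho}
\begin{gathered}
\mathrm{dist}\big((q,\xi),\Phi_t(\Sigma)\big)\le Ce^{Ct}\lambda^{1/2}\quad\text{on }\mathrm{supp}\,\rho_t,\\
\|\nabla\rho_t\|_\infty\le Ce^{Ct}\lambda^{-1/2}.
\end{gathered}
\end{equation}
In particular, the support stays in the region where the cutoff equals $1$, and so
\begin{equation}\label{eq:Liouville}
\partial_t\rho+\nabla\tE\cdot\nabla_q\rho+\mathsf F\cdot\nabla_\xi\rho=0 .
\end{equation}
By \eqref{eq:moll} and the variational equations of the flow, each higher derivative of $\rho$ is bounded by a constant times a power of $e^{Ct}/\lambda$. By \eqref{eq:small}, $\rho$ is tame.

Next we localize in energy. Choose a real $\zeta\in C_c^\infty((1,2))$ with $\int\zeta^2=1$, and put
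\[
f_t(y)=\int_{|y|/\lambda_t}^\infty\zeta(s)^2ds,\qquad\zeta_t(y)=\lambda_t^{-1/2}\zeta(y/\lambda_t).
\]
Then $0\le f_t\le1$, $f_t=1$ on $[-\lambda_t,\lambda_t]$, and $f_t$ is supported in $[-2\lambda_t,2\lambda_t]$. On the spectrum of $\tK$,
\begin{equation}\label{eq:f}
f_t'(y)=-\zeta_t(y)^2,\qquad\partial_tf_t(y)=Ly\,\zeta_t(y)^2 .
\end{equation}
We also put $\chi_t(y)=\chi(y/\lambda_t)$, where $\chi\in C_c^\infty((-3,3))$ takes values in $[0,1]$ and equals $1$ on $[-2,2]$.

The Lyapunov functional is $\bbE_t[F]$, where
\begin{equation}\label{eq:F}
F(t,q,\xi)=\rho_t(q,\xi)\,f_t(\tK(\xi)).
\end{equation}
Clearly $F$ commutes with $H(\xi)$.

\subsubsection{A lower bound for its rate of change}

\begin{proposition}\label{pr:rate}
The function $F$ is admissible, and there is an admissible $Y$ such that
\[
\cL F+i[H(\xi),Y]=X_++X_0,\qquad X_+\ge0,\qquad\|X_0\|\le Ce^{Ct}\lambda^{1/2}.
\]
\end{proposition}

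\begin{proof}
\noindent{\it Step 1. Functional calculus.}
Let $R=(\tK-z)^{-1}$, with $z$ in a bounded subset of $\bbC\setminus\bbR$. By Proposition \ref{pr:wp}(i),
\[
\|\cN R\|+\|D_jR\|+\|D_jRD_k\|\le C|\mathrm{Im}\,z|^{-1}.
\]
Moreover, $\partial_{\xi_j}R=-RD_jR$, and $\partial_{\xi_k}D_j$ is a tame scalar. So all derivatives of $\cN R$, $D_jR$ and $D_jRD_k$ are bounded by powers of $\lambda^{-1}$ and $|\mathrm{Im}\,z|^{-1}$.

Let $u$ be one of the functions $f_t,\zeta_t,\chi_t$. The Helffer--Sj\"ostrand formula \cite[Chapter 8]{DS} states that
\[
u(\tK)=\int R\,d\nu_u(z),\qquad u'(\tK)=-\int R^2\,d\nu_u(z),
\]
where $d\nu_u=\pi^{-1}\bar\partial\tilde u\,d^2z$ and $\tilde u$ is a compactly supported almost analytic extension of $u$. We obtain $\tilde u$ by rescaling a fixed extension. Then each integral $\int|\mathrm{Im}\,z|^{-l}d|\nu_u|$ is bounded by a constant times a power of $\lambda^{-1}$, and the same holds for the time derivatives of $\nu_u$. It follows that $\cN u(\tK)$, $D_ju(\tK)$ and $u(\tK)D_j$ are tame. In particular, $F$ is admissible.

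\noindent{\it Step 2. Commutators.}
Write $X\equiv X'$ if $X-X'=[H(\xi),Y]$ for some $Y$ such that $\cN Y$ and $\cN Y^*$ are tame. For bounded $X$ we have the identity
\[
[R,X]=-[H(\xi),RXR].
\]
Hence, if $X(z)$ and its derivatives are bounded by powers of $\lambda^{-1}$ and $|\mathrm{Im}\,z|^{-1}$, then
\begin{equation}\label{eq:cyc}
\int[R,X(z)]\,d\nu_u(z)\equiv0 .
\end{equation}
In particular, $u(\tK)X\equiv Xu(\tK)$ for every tame $X$.

For the rest of the proof, $f,\zeta,\chi$ stand for the operators $f_t(\tK),\zeta_t(\tK),\chi_t(\tK)$. We draw four consequences from \eqref{eq:cyc}. First, by \eqref{eq:f},
\begin{equation}\label{eq:c1}
\partial_{\xi_j}f=-\int RD_jR\,d\nu_{f_t}\equiv-\int D_jR^2\,d\nu_{f_t}=-D_j\zeta^2\equiv-\zeta D_j\zeta .
\end{equation}
Second, because $\Omega$ is antisymmetric,
\begin{equation}\label{eq:c2}
\begin{split}
\Omega_{jk}\,D_k\circ\partial_{\xi_j}f&=-\tfrac12\Omega_{jk}\int(D_kRD_jR+RD_jRD_k)\,d\nu_{f_t}\\
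&=\tfrac12\Omega_{jk}\int[R,D_kRD_j]\,d\nu_{f_t}\equiv0 .
\end{split}
\end{equation}
Finally, since $f=f\chi=\chi f$, and since $S$ is bounded,
\begin{equation}\label{eq:c3}
D_k\circ f\equiv\tfrac12(\chi D_kf+fD_k\chi),\qquad[S\cdot\Bex,f]\equiv0 .
\end{equation}

\noindent{\it Step 3. Positivity.}
We insert \eqref{eq:F} and $v_k=\partial_k\tE+D_k$ into \eqref{eq:L}. The scalar multiples of $f$ cancel by \eqref{eq:Liouville}. What remains is
\begin{align*}
\cL F={}&\rho\,\Big(\partial_tf+\mathsf F_j\partial_{\xi_j}f+\Omega_{jk}D_k\circ\partial_{\xi_j}f-i[S\cdot\Bex,f]\Big)\\
&+\big(\partial_{q_k}\rho+\Omega_{jk}\partial_{\xi_j}\rho\big)\,D_k\circ f .
\end{align*}
By \eqref{eq:f} and \eqref{eq:c1}--\eqref{eq:c3}, we have $\cL F\equiv X_++X_0$, where
\begin{align*}
X_+&=\rho\,\zeta\,(L\tK-\mathsf F_jD_j)\,\zeta,\\
X_0&=\tfrac12\big(\partial_{q_k}\rho+\Omega_{jk}\partial_{\xi_j}\rho\big)(\chi D_kf+fD_k\chi).
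\end{align*}
Each term of the corresponding $Y$ contains the factor $\rho$ or one of its derivatives. So $Y$ is admissible.

The term $\mathsf F_jD_j$ in $X_+$ is the one in \eqref{eq:heur}. The range of $\zeta$ lies in the spectral subspace $\lambda_t\le\tK\le2\lambda_t$. By \eqref{eq:key} and the choice of $L$,
\[
\zeta\,\mathsf F_jD_j\,\zeta\le L\lambda_t\zeta^2\le\zeta\,L\tK\,\zeta .
\]
Thus $X_+\ge0$. Finally, \eqref{eq:key} and \eqref{eq:rho} give
\[
\|X_0\|\le C\lambda_t\|\nabla\rho_t\|_\infty\le Ce^{Ct}\lambda^{1/2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorems \ref{th:intro} and \ref{th:main}}

\begin{proof}[Proof of Theorem \ref{th:main}]
Apply Lemma \ref{lm:Ehr} to the functions $F,Y$ of Proposition \ref{pr:rate}, and put $c=1/(N+1)$. For $\lambda\ge\varepsilon^c$ we have $\varepsilon\lambda^{-N}\le\lambda$. Since $\bbE_t$ is positive,
\[
\bbE_{t_1}[F]\ge\bbE_0[F]-Ce^{Ct_1}\lambda^{1/2}.
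\]
By \eqref{eq:mu},
\[
\bbE_t[F]=\int\rho_t(q,\xi)\,f_t\big(\kappa+E(\xi)-\tE(\xi)\big)\,d\mu_t ,
\]
and the integrand takes values in $[0,1]$.

At $t=0$, the integrand equals $1$ on $\Sigma\times[0,\lambda]$, by \eqref{eq:moll}. At $t=t_1$, it vanishes unless $\kappa\le3\lambda e^{Lt_1}$ and $(q,\xi)$ lies within distance $Ce^{Ct_1}\lambda^{1/2}$ of $\Phi_{t_1}(\Sigma)$, by \eqref{eq:rho}. This gives \eqref{eq:main} when the constant in $\eta$ is large enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:egorov}]
Let $U$ be the open set of initial values whose trajectories satisfy $|\xi(s)|<p_*$ on $[0,t]$. Let $O\subset\bbR^6\times[0,\infty)$ be relatively open, and put
\[
U_O=\{y\in U:(\Phi_t(y),0)\in O\}.
\]
Given a compact $Z\subset U_O$, choose a compact neighbourhood $\Sigma\subset U_O$ of $Z$. For small fixed $\lambda$, the set on the left side of \eqref{eq:main} is contained in $O$. Hence
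\[
\liminf_{\varepsilon\to0}\mu_t(O)\ge\liminf_{\varepsilon\to0}\mu_0(\Sigma\times[0,\lambda])-\eta\ge\nu(Z)-\eta .
\]
Letting $\lambda\to0$ and exhausting $U_O$ by compact sets gives $\liminf\mu_t(O)\ge\nu(U_O)$. This is equivalent to the asserted weak convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:intro}]
We use Theorem \ref{th:main} with $(1+p_*)/2$ in place of $p_*$. Prefactors may now depend on $M$. Let $\Sigma$ be the ball of radius $\varepsilon^{1/4}$ around $(q_0,\xi_0)$.

By the first hypothesis, Remark \ref{rm:marg} and the Lipschitz continuity of $a$, the second moment of $(q-q_0,\xi-\xi_0)$ under $\mu_0$ is $O(\varepsilon)$. So $\mu_0(\Sigma\times[0,\infty))\ge1-C\varepsilon^{1/2}$.

The velocity operator in $H^\varepsilon(0)$ is $v(\xi_0)+(\hat p-a(0,x)-\xi_0)$. The two hypotheses therefore give $K(\xi_0)[\Psi_0]\le C\varepsilon^{1/2}$. On $\Sigma$, \eqref{eq:v2} and the Lipschitz continuity of $E$ imply
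\[
K(\xi)\le2K(\xi_0)+C\varepsilon^{1/4}.
\]
Since $W$ is an isometry that commutes with operators on $\cH$, it follows that $\int_{\Sigma\times[0,\infty)}\kappa\,d\mu_0\le C\varepsilon^{1/4}$. Let $c_1$ be the smaller of $1/8$ and the exponent in Theorem \ref{th:main}, and put $\lambda=\varepsilon^{c_1}$. By Markov's inequality,
\[
\mu_0(\Sigma\times[0,\lambda])\ge1-C\varepsilon^{1/8}.
\]

Now let $t<\min(T,c|\log\varepsilon|)$, with $c$ small. By Gronwall's inequality, the trajectories starting in $\Sigma$ remain within $e^{Ct}\varepsilon^{1/4}\le\varepsilon^{1/8}$ of the given one. Theorem \ref{th:main} thus applies, with $\eta\le C\varepsilon^{c_1/4}$, and yields
\[
\mu_t\big(|q-q(t)|>C\varepsilon^{c_1/4}\big)\le C\varepsilon^{c_1/4}.
\]
By Remark \ref{rm:marg}, the same bound, with a larger $C$, holds for the distribution of $x$. The theorem follows if $c<c_1/4$.
\end{proof}

\section{Two physical applications}\label{sec:appl}

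In both examples, the initial state is a wave packet as in Theorem \ref{th:intro}.

\subsection{Cyclotron motion and the renormalized mass}

By rotation invariance, $E$ is a radial function. Proposition \ref{pr:static}(i) then shows that, for $0<|\xi|\le p_*$,
\[
\nabla E(\xi)=\frac{\xi}{m_*(|\xi|)},\qquad1\le m_*\le2 .
\]
Let $V=0$. Let $a$ be independent of time, with $\Bex$ equal to a constant $B_0\ne0$ in a large ball. If $\xi_0\ne0$ is orthogonal to $B_0$, the solution of \eqref{eq:Lorentz} runs along a circle of radius $|\xi_0|/|B_0|$, with angular frequency
\[
\omega_c=\frac{|B_0|}{m_*(|\xi_0|)} .
\]
Suppose that the ball contains this circle. Theorem \ref{th:intro} applies with $T=\infty$, and the electron follows the circular orbit for a number of revolutions of order $|\log\varepsilon|$. The mass read off from the cyclotron frequency is therefore the one determined by the energy--momentum relation of the model with massless photons.

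\subsection{Acceleration by an electric pulse}

Let $a=0$ and $\xi_0=0$. Suppose that $\Eex(t,x)=E_0(t)$ in a region containing the trajectory, and that $|\int_0^tE_0(s)\,ds|<p_*$ for $t\le T<\infty$. Then
\[
\xi(t)=\int_0^tE_0(s)\,ds,\qquad q(t)=q_0+\int_0^t\nabla E(\xi(s))\,ds .
\]
By the proof of Theorem \ref{th:intro}, $\mu_0$ converges to the point mass at $(q_0,0,0)$. By Corollary \ref{co:egorov}, $\mu_T$ converges to the point mass at $(q(T),\xi(T),0)$.

Thus the electron can be accelerated from rest to a momentum of order one while its excess energy tends to zero in probability. For $g>0$ and $\xi(T)\ne0$, this is an adiabatic theorem for a spectral threshold which is neither isolated nor, by \cite{HH}, an eigenvalue.

\section{Appendix}

\noindent{\bf Rate of change of observables, Section \ref{sec:proof}}

\medskip
Let $\Op(X)$ be the Weyl quantization, with parameter $\varepsilon$, of a smooth function $X(q,p)$ with values in the bounded operators on $\cH$. Let $|X|_n$ be the supremum of the norms of its derivatives of order at most $n$. Put $\{s,X\}=\nabla_ps\cdot\nabla_qX-\nabla_qs\cdot\nabla_pX$. We use three standard facts, valid for a fixed integer $n$; see \cite[Chapter 7]{DS} and, for operator-valued symbols, \cite[Appendix A]{Te}.

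\begin{itemize}
\item[(W1)] $\|\Op(X)\|\le C|X|_n$.
\item[(W2)] Let $s$ be a scalar polynomial in $p$ of degree at most two, whose coefficients are smooth functions of $q$, bounded with all their derivatives. If $X$ is supported in a fixed bounded range of $p$, then, in operator norm,
\begin{align*}
\Op(s)\Op(X)&=\Op\big(sX+\tfrac\varepsilon{2i}\{s,X\}\big)+O(\varepsilon^2|X|_n),\\
\Op(X)\Op(s)&=\Op\big(sX-\tfrac\varepsilon{2i}\{s,X\}\big)+O(\varepsilon^2|X|_n).
\end{align*}
\item[(W3)] $W^*XW$ is the Weyl quantization of the convolution of $X$ with the Gaussian $(\pi\varepsilon)^{-3}e^{-(|q|^2+|p|^2)/\varepsilon}$. By (W1) and Taylor's formula, it follows that $\|W^*XW-\Op(X)\|\le C\varepsilon|X|_{n+2}$.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{lm:Ehr}]
We regard functions of $(t,q,\xi)$ as functions of $(t,q,p)$, through $\xi=p-a(t,q)$. On the core $\mathcal S(\bbR^3)\otimes\Dom(\cN)$,
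\[
H^\varepsilon(t)=H(0)+v_k(0)\Op(\xi_k)+\Op\big(\tfrac12|\xi|^2+V\big)-\varepsilon S_k\Op(\Bex_k).
\]
Each term has the form $T\,\Op(s)$, where $s$ is as in (W2) and $T$ is a constant, symmetric, $\cN$-bounded operator on $\cH$.

Let $X$ be admissible. Then $TX$ and $XT$ are tame, and (W2) gives
\[
\frac i\varepsilon[T\,\Op(s),\Op(X)]=\Op\Big(\frac i\varepsilon s[T,X]+T\circ\{s,X\}\Big)+O(\varepsilon\lambda^{-N}).
\]
In the variables $(t,q,\xi)$, the chain rule yields
\begin{gather*}
\{\xi_k,X\}=\partial_{q_k}X+\Omega_{jk}\partial_{\xi_j}X,\qquad\{\tfrac12|\xi|^2,X\}=\xi_k\{\xi_k,X\},\\
\{V,X\}=-\nabla V\cdot\nabla_\xi X,\qquad\partial_tX\big|_p=\partial_tX-\partial_ta\cdot\nabla_\xi X .
\end{gather*}
Summing the terms, and using $v_k(0)+\xi_k=v_k(\xi)$, we obtain
\[
\partial_t\Op(X)+\frac i\varepsilon[H^\varepsilon(t),\Op(X)]=\Op\Big(\frac i\varepsilon[H(\xi),X]+\cL X\Big)+O(\varepsilon\lambda^{-N}).
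\]
The right side is bounded. The identity therefore extends, in the sense of forms, from the core to the domain of $H^\varepsilon(t)$.

Take $X=F+\varepsilon Y$, and let $\Psi_0$ belong to that domain. Since $[H(\xi),F]=0$ and $\cL Y$ is tame, Proposition \ref{pr:wp}(ii) and (W1) give
\[
\frac d{dt}\big\langle\Psi_t,\Op(F+\varepsilon Y)\Psi_t\big\rangle=\big\langle\Psi_t,\Op\big(\cL F+i[H(\xi),Y]\big)\Psi_t\big\rangle+O(\varepsilon\lambda^{-N}).
\]
We integrate over $[0,t_1]$ and bound the boundary terms containing $\varepsilon Y$ by (W1). By (W3), each remaining expectation can be replaced by $\bbE_t$, with an error $O(\varepsilon\lambda^{-N})$. This proves the lemma for $\Psi_0$ in the domain. The general case follows by density, since the final inequality involves only bounded operators.
\end{proof}

\end{document}
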